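# Bray's volume comparison with a Ricci threshold of optimal order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $c>0$ such that, in every dimension $n\ge3$, a complete manifold with $\mathrm{Ric}\ge n-1-c$ and scalar curvature at least $n(n-1)$ has volume at most that of the unit sphere. The statement is false with $c=2$. Thus the optimal constant in Bray's conjecture, whose existence was recently proved by Jiang, Li and Wang, is $1-\Theta(1/n)$. Along the way we prove the differentiable volume sphere theorem with a pinching constant independent of the dimension.

## 1. Introduction

Manifolds are smooth, connected and of dimension $n\ge3$. We write $|M|$ for volume and $R_g$ for scalar curvature. Let $\varepsilon_n^*$ be the infimum of those $\varepsilon\in(0,1]$ for which every complete $(M^n,g)$ with
$$\mathrm{Ric}_g\ge\varepsilon(n-1)g,\qquad R_g\ge n(n-1)$$
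satisfies $|M|\le|S^n|$. Bray [Bray] conjectured that $\varepsilon_n^*<1$.

**Known results.** Bray proved the case $n=3$. Gursky and Viaclovsky [GV] showed that $\varepsilon_3^*\le1/2$, and Brendle [Bre] proved the corresponding rigidity. Yuan [Yu] and Zhang [Zh] treated higher dimensions under additional hypotheses. Kwong [Kw] proved an explicit volume bound that agrees with Bray's to first order.

Jiang, Li and Wang [JLW] proved the conjecture in all dimensions, with rigidity; see also Fan and Yu [FY]. The gap $1-\varepsilon$ obtained in [JLW] is at most
$$\tfrac n{n-1}e^{-1/n}-1\sim \tfrac1{2n^2}.$$
It is further restricted by an unspecified dimensional constant from a Ricci flow theorem of Ma and Wang [MW]. That proof therefore gives no rate for $1-\varepsilon_n^*$.

**New results.** We determine $1-\varepsilon_n^*$ up to an absolute factor.

**Theorem A.** *There is an absolute constant $c\in(0,1)$ with the following property. If $n\ge3$ and $(M^n,g)$ is complete with*
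$$\mathrm{Ric}_g\ge(n-1-c)g,\qquad R_g\ge n(n-1),$$
*then $|M|\le|S^n|$, with equality only for the unit sphere. With $c=2$ the inequality fails in every dimension. In particular,*
$$\frac c{n-1}\le1-\varepsilon_n^*\le\frac2{n-1}.$$

By the maximum principle argument of [JLW, §5], the same threshold works in their $Q$-curvature comparison. The first half of our proof gives the following result.

**Theorem B.** *There are absolute constants $\delta_0,C>0$ with the following property. Let $(M^n,g)$ be closed, with $\mathrm{Ric}_g\ge(n-1)g$ and $|M|=e^{-\delta}|S^n|$, where $\delta\le\delta_0$. Then $M$ is diffeomorphic to $S^n$, and its nonzero Laplace eigenvalues satisfy*
$$0\le\sum_{a=1}^{n+1}(\lambda_a-n)\le Cn\delta .$$

With a dimension-dependent pinching constant, the sphere theorem is due to Perelman [Per] (homeomorphism) and Cheeger–Colding [CC] (diffeomorphism). In that setting, eigenvalue pinching is due to Petersen [Pet], and Wang and Zhao [WZ] showed that the eigenfunctions give a diffeomorphism. To my knowledge, no dimension-independent constant was known.

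The proofs use neither Ricci flow nor a compactness argument, and they do not rely on [JLW]. The constants are effective but small, and I do not compute them. For $n=3$ the results of [Bray, GV] remain stronger. The exact value of $\varepsilon_n^*$ for $n\ge4$ is not determined here.

**Method.** We work on the cone over $M$ with its Gaussian measure, where the relevant inequalities are dimension-free. Sections 3 and 4 prove Theorem B from entropy estimates for Brownian bridges. Section 5 is a second-order argument in harmonic coordinates, carried out directly on the given metric.

Several ideas are borrowed. The use of entropy and log-Sobolev inequalities for Bray's problem comes from [JLW]. The relation between Nash entropy and the Fisher metric of the heat kernel appears in [Bam, CK, Ge]. The quantity $b(t)$ in Section 4 is the Gigli–Mantegazza metric [GM], which Kong and Zhu [KZ] used to study volume growth.

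**Conventions.** The constants $C$ and $O(\cdot)$ are absolute; in particular, they do not depend on $n$. Constants $C'$ may depend on $M$ and other fixed data. Matrices and tensors carry the Hilbert–Schmidt norm.

## 2. The cone

Let $(M^n,g)$ be closed, and put $N=n+1$ and $\theta=|M|/|S^n|$. Let $\mathcal C$ be the metric cone over $M$, with vertex $o$, smooth part $\mathcal C^\circ$ and metric $\bar g=dr^2+r^2g$. The symbols $\nabla,\Delta,\mathrm{Ric}$ refer to $\bar g$. We have $\mathrm{Ric}=\mathrm{Ric}_g-(n-1)g$, and the scalar curvature of $\bar g$ is $r^{-2}(R_g-n(n-1))$.

Write $E$ for integration against the probability measure
$$\gamma=\theta^{-1}(2\pi)^{-N/2}e^{-r^2/2}\,d\mathrm{vol}.$$
The operator $L=\Delta-r\partial_r$ is symmetric for $\gamma$, and its Bakry–Émery tensor is $\mathrm{Ric}+\bar g$.

Let $u_0,u_1,\dots$ be orthonormal eigenfunctions of $M$, with eigenvalues $0=\lambda_0<\lambda_1\le\cdots$. Define $\alpha_a\ge0$ by $\alpha_a(\alpha_a+n-1)=\lambda_a$, and put $\beta_a=\alpha_a-1$. Then
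$$\lambda_a-n=\beta_a(\alpha_a+n).\tag{2.1}$$
For $a\ge1$ let $U_a$ be a positive multiple of $r^{\alpha_a}u_a$, to be normalized later. We have $\Delta U_a=0$ and $LU_a=-\alpha_aU_a$.

### 2.1. Facts about the heat flow

In this subsection assume $\mathrm{Ric}_g\ge(n-1)g$. Then $\mathcal C$ is an $\mathrm{RCD}(0,N)$ space [Ket] with asymptotic volume ratio $\theta\le1$, and $o$ has zero capacity. We use the following known facts.

**Heat kernel** [AGS, Ji, JLZ]. The semigroup $P_t=e^{t\Delta}$ does not increase Lipschitz constants. It maps bounded Borel functions into the class $\mathcal T$ of bounded Lipschitz functions that are smooth on $\mathcal C^\circ$. For each $\epsilon\in(0,1]$ its kernel satisfies
$$p_t\ge \frac{t^{-N/2}}{C'}e^{-d^2/((4-\epsilon)t)},\qquad p_t+\sqrt t\,|\nabla p_t|\le C't^{-N/2}e^{-d^2/((4+\epsilon)t)}.\tag{2.2}$$
It also satisfies the Li–Yau inequality $|\nabla\log p_t|^2-\partial_t\log p_t\le N/(2t)$. Laplacian comparison [Gi] gives $\int d(x,\cdot)^2p_t(x,\cdot)\le2Nt$.

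**Brownian motion** (see [Hsu]). Let $X_t$ be the diffusion with generator $\Delta$ started at $x\in\mathcal C$. Write $\mathbf E$ for its expectation, $\mathcal F_t$ for its filtration and $\nu_t$ for the law of $X_t$. Its radial part is a Bessel process of dimension $N$, so $X_t\in\mathcal C^\circ$ for all $t>0$. Write its Itô differential as $\sqrt2\,dB_t$.

Let $Q_{s,t}:T_{X_s}\mathcal C\to T_{X_t}\mathcal C$ be damped parallel transport, defined by $\frac{D}{dt}Q_{s,t}=-\mathrm{Ric}\,Q_{s,t}$ and $Q_{s,s}=I$. It is a contraction. For $f\in\mathcal T$, the process $u\mapsto dP_{t-u}f\circ Q_{s,u}$ is a bounded local martingale, hence a martingale. For $x\in\mathcal C^\circ$ and $v\in T_x\mathcal C$ this gives Bismut's formulas
$$dP_tf(v)=\mathbf E\,df(Q_{0,t}v)=\frac1{\sqrt2\,t}\,\mathbf E\Big[f(X_t)\int_0^t\langle Q_{0,u}v,dB_u\rangle\Big].\tag{2.3}$$

**Local inequalities** [BGL, §§4.7, 5.5]. The resulting bound $|\nabla P_tf|\le P_t|\nabla f|$ implies
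$$2t|\nabla P_tf|^2(x)\le\mathrm{Var}_{\nu_t}f\le2t\int|\nabla f|^2d\nu_t,\qquad \mathrm{Ent}_{\nu_t}(f^2)\le4t\int|\nabla f|^2d\nu_t.\tag{2.4}$$
It also implies local hypercontractivity, $\|P_2f\|_{L^2(\nu_1)}\le\|f\|_{L^{4/3}(\nu_3)}$. By duality,
$$\big\|\mathbf E[f(X_1)\mid X_s]\big\|_4\le\|f(X_1)\|_2\qquad(s\ge3).\tag{2.5}$$
For $t\le T$ we have
$$\mathrm{Var}_{\nu_t}(P_{T-t}f)=2\int_0^tP_u|\nabla P_{T-u}f|^2(x)\,du\le\frac tT\,\mathrm{Var}_{\nu_T}f,\tag{2.6}$$
because the integrand is nondecreasing in $u$.

**The sharp log-Sobolev inequality** [BKT]. For a probability density $\varrho$ on $\mathcal C$ put $\mathsf S(\varrho)=-\int\varrho\log\varrho$ and $\mathsf I(\varrho)=\int|\nabla\varrho|^2/\varrho$. If $\sqrt\varrho\in W^{1,2}$, then
$$\mathsf S(\varrho)+\frac N2\log\frac{\mathsf I(\varrho)}{2\pi eN}\ge\log\theta.$$
Equivalently, for every $\tau>0$,
$$\mathcal W(\varrho,\tau):=\tau\mathsf I(\varrho)+\mathsf S(\varrho)-\tfrac N2\log(4\pi\tau)-N\ge\log\theta.\tag{2.7}$$

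### 2.2. The Gram matrix

Now assume only that $\mathrm{Ric}_g\ge(n-1-\sigma)g$ with $0\le\sigma\le1/8$. Then $\mathrm{Ric}\ge-\sigma r^{-2}\bar g$, and
$$\mathrm{Var}_\gamma f\le2E|\nabla f|^2,\qquad \mathrm{Ent}_\gamma(f^2)\le4E|\nabla f|^2,\qquad N\,E(r^{-2}f^2)\le4E(f^2+|\nabla f|^2).\tag{2.8}$$

For the first two inequalities, multiply $g$ by $1-\sigma/(n-1)$. This does not change $\gamma$, which is now the heat kernel measure from $o$ at time $1/2$, so (2.4) applies. The third is a Hardy inequality. Since $\mathrm{div}_\gamma(r^{-1}\partial_r)=(N-2)r^{-2}-1$, we have
$$(N-2)E(r^{-2}f^2)=Ef^2-2E(r^{-1}f\partial_rf).$$
Now use Cauchy–Schwarz and $N\ge4$.

Fix $k$ and suppose that $|\beta_a|\le\sigma$ for $1\le a\le k$. Put $U=(U_1,\dots,U_k)$ and $\beta=\mathrm{diag}(\beta_1,\dots,\beta_k)$, and define
$$G_{ab}=\langle\nabla U_a,\nabla U_b\rangle,\quad H=G-I,\quad A_a=\nabla^2U_a,\quad \mathcal A_{ab}=\langle A_a,A_b\rangle,\quad \mathcal R_{ab}=\mathrm{Ric}(\nabla U_a,\nabla U_b).$$
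Bochner's formula reads $\frac12LG=\mathcal A+\mathcal R-\frac12(\beta G+G\beta)$. Testing against a symmetric matrix function $\Pi$ gives
$$\tfrac12E\langle\nabla G,\nabla\Pi\rangle+E\langle\mathcal A,\Pi\rangle+E\langle\mathcal R,\Pi\rangle=E\,\mathrm{tr}(\beta G\Pi).\tag{2.9}$$
Every vector field to which we apply the divergence theorem, here and in Section 5, is $O(r^{-2})$ at the vertex and of polynomial growth at infinity, with constants depending on $M$. Since $N\ge4$, the two ends contribute no boundary terms.

**Lemma 2.1.** *Put $\mathcal D=E|A|^2+|EH|^2$. If $\sigma$ is below an absolute constant, then*
$$E(|H|^2+|\nabla H|^2)\le C\mathcal D.$$
*If $\mathcal D$ is also below an absolute constant, then $E\,\mathrm{tr}(G-5I)_+\le C\sigma\mathcal D$.*

*Proof.* Let $\varphi$ be smooth and convex, equal to $0$ for $x\le3$ and to $x-4$ for $x\ge5$. Take $\Pi=\varphi(G)$ in (2.9). Since $0\le x\varphi(x)\le(x-1)^2$, the Hardy inequality gives
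$$E\langle\nabla G,\nabla\Pi\rangle\le2\sigma E\big[(1+r^{-2})|H|^2\big]\le C\sigma E(|H|^2+|\nabla H|^2).\tag{2.10}$$

At a given point, rotate $\mathbb R^k$ so that $G$ is diagonal. Then $\nabla\Pi_{ab}=\varphi_{ab}\nabla G_{ab}$, where $\varphi_{ab}\in[0,1]$ is the divided difference of $\varphi$ at $G_{aa}$ and $G_{bb}$. If one of these two eigenvalues is at least $8$, convexity gives $\varphi_{ab}\ge1/2$.

The remaining entries contribute at most $32|A|^2$ to $|\nabla G|^2$. Indeed, $\nabla G_{ab}=A_a(\nabla U_b,\cdot)+A_b(\nabla U_a,\cdot)$, and the vectors $\nabla U_b$ are orthogonal at this point. Thus
$$|\nabla H|^2\le32|A|^2+2\langle\nabla G,\nabla\Pi\rangle,\qquad|\nabla\Pi|^2\le\langle\nabla G,\nabla\Pi\rangle .$$
Combining this with (2.10) and $E|H|^2\le|EH|^2+2E|\nabla H|^2$ proves the first claim. It also gives $E|\nabla\Pi|^2\le C\sigma\mathcal D$.

If $\mathcal D$ is small, then $\Pi=0$ on a set of measure at least $1/2$. The Poincaré inequality then gives $E|\Pi|^2\le C\sigma\mathcal D$. Finally, $\mathrm{tr}(G-5I)_+\le|\Pi|^2$. ∎

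## 3. Brownian motion under almost maximal volume

In Sections 3 and 4 we assume $\mathrm{Ric}_g\ge(n-1)g$ and write $\theta=e^{-\delta}$. Lichnerowicz's estimate gives $\beta_a\ge0$ for $a\ge1$.

For all $x$ and $t$,
$$\mathsf I(p_t(x,\cdot))\le\frac N{2t},\qquad-\delta\le\mathsf S(p_t(x,\cdot))-\frac N2\log(4\pi et)\le0.\tag{3.1}$$
The first inequality is the integrated Li–Yau inequality. Together with (2.7), it gives the lower entropy bound. The upper bound follows from Gibbs' inequality
$$\mathsf S(p_t)\le\int\frac{d^2}{4t}\,p_t+\log\int e^{-d^2/4t},$$
the second moment bound, and Bishop–Gromov comparison.

For $y\in\mathcal C^\circ$ define the Fisher metric and its trace defect by
$$\mathsf F_t=2t\int d_y\log p_t(y,z)\otimes d_y\log p_t(y,z)\;p_t(y,z)\,dz,\qquad\mathsf d_t(y)=N-\mathrm{tr}\,\mathsf F_t.$$
The first inequality in (2.4) says that $\mathsf F_t\le\bar g$.

Let $0<a<b<T$. Apply Itô's formula for the function $x\log x$ to the bounded martingale $p_{T-s}(X_s,z)$, $s\in[a,b]$, and integrate in $z$. This gives
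$$\int_a^b\frac{\mathbf E\,\mathrm{tr}\,\mathsf F_{T-s}(X_s)}{2(T-s)}\,ds=\mathbf E\,\mathsf S(p_{T-a}(X_a,\cdot))-\mathbf E\,\mathsf S(p_{T-b}(X_b,\cdot))\ge\frac N2\log\frac{T-a}{T-b}-\delta .$$
Consequently,
$$\mathbf E\,\mathsf d_{T-s}(X_s)\le\frac{2T\delta}{b-a}\quad\text{for some }s\in[a,b].\tag{3.2}$$

The first lemma says that $Q_{s,t}$ is almost orthogonal and is almost determined by the endpoints of the path.

**Lemma 3.1.** *Let $O_{s,t}=\mathbf E[Q_{s,t}\mid X_s,X_t]$ and $\mathsf h(s,t)=N-\mathbf E|O_{s,t}|^2$. For $0<s<t$ we have $0\le\mathsf h(s,t)\le16\,\delta\,t/s$.*

*Proof.* Each $O_{s,t}$ is a contraction, so $\mathsf h\ge0$. If $s'\le s<t\le t'$, the Markov property gives
$$O_{s',t'}=\mathbf E[O_{t,t'}O_{s,t}O_{s',s}\mid X_{s'},X_{t'}].$$
Hence $\mathsf h(s,t)\le\mathsf h(s',t')$.

Start the process at $y\in\mathcal C^\circ$. Let $(e_i)$ be an orthonormal basis at $y$, and let $f_1,\dots,f_N\in\mathcal T$. For every $u\in(0,\tau)$,
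$$\sum_idP_\tau f_i(e_i)=\mathbf E_y\sum_idP_{\tau-u}f_i(O_{0,u}e_i).$$
Average over $u$, and apply Cauchy–Schwarz and the identity in (2.6):
$$\Big(\sum_idP_\tau f_i(e_i)\Big)^2\le\frac1{2\tau^2}\Big(\int_0^\tau\mathbf E_y|O_{0,u}|^2du\Big)\sum_iP_\tau f_i^2(y).$$
Taking the supremum over the $f_i$ yields $\mathrm{tr}\,\mathsf F_\tau(y)\le\tau^{-1}\int_0^\tau\mathbf E_y|O_{0,u}|^2du$.

Now put $T=2t$ and choose $s'\in[s/2,s]$ by (3.2). Then
$$\frac{8\delta t}s\ge\mathbf E\,\mathsf d_{T-s'}(X_{s'})\ge\frac1T\int_t^T\mathsf h(s',u)\,du\ge\frac12\mathsf h(s,t).\qquad∎$$

The second lemma says that a Brownian bridge forgets its early position. Its proof rests on the fact that the bridge marginals are, on average, almost extremal in (2.7).

**Lemma 3.2.** *Let $0<s<t<T$, and let $F$ be a function of $(X_s,X_T)$ with $|F|\le1$. Then*
$$\big\|\mathbf E[F\mid X_t,X_T]-\mathbf E[F\mid X_T]\big\|_2^2\le\frac2{\log(t/s)}+64\,\delta .$$

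*Proof.* Write $p_u=p_u(x,\cdot)$. For $s<u\le t$ put
$$F_u(\cdot,z)=P_{u-s}\big(F(\cdot,z)p_s\big)/p_u .$$
Then $F_u(X_u,X_T)$ is the conditional expectation of $F$ given the path on $[u,T]$. Hence $\mathbf E\,\mathrm{Var}(F_u\mid X_T)$ is nonincreasing in $u$, and it suffices to bound it at one time $u\in(s,t)$.

For fixed $z$ we have $0\le p_uF_u^2\le p_u$ and
$$(\partial_u-\Delta)(p_uF_u^2)=-2p_u|\nabla F_u|^2.$$
Itô's formula along a Brownian motion started at $z$ gives
$$2\int_s^tP_{T-u}\big(p_u|\nabla F_u(\cdot,z)|^2\big)(z)\,du\le p_T(x,z).$$
Integrating in $z$ gives $2\int_s^t\mathbf E|\nabla F_u|^2\,du\le1$. We can therefore fix $u\in(s,t)$ with
$$u\,\mathbf E|\nabla F_u|^2(X_u,X_T)\le\frac1{2\log(t/s)}.\tag{3.3}$$

Let $\varrho_z(y)=p_u(x,y)p_{T-u}(y,z)/p_T(x,z)$ be the density of $X_u$ given $X_T=z$. Put $\tau=u(T-u)/T\le u$. The chain rule for entropy and (3.1) give
$$\mathbf E\,\mathsf S(\varrho_{X_T})=\mathsf S(p_u)+\mathbf E\,\mathsf S(p_{T-u}(X_u,\cdot))-\mathsf S(p_T)\le\tfrac N2\log(4\pi e\tau)+\delta .$$
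Since $\int\nabla_yp_{T-u}(y,z)\,dz=0$, the cross term in the averaged Fisher information vanishes, and
$$\mathbf E\,\mathsf I(\varrho_{X_T})=\mathsf I(p_u)+\frac{\mathbf E\,\mathrm{tr}\,\mathsf F_{T-u}(X_u)}{2(T-u)}\le\frac N{2\tau}.$$
Therefore $\mathbf E\,\mathcal W(\varrho_{X_T},\tau)\le\delta$.

Fix $z$, and put $\varrho=\varrho_z$ and $f=\frac14\big(F_u(\cdot,z)-\int F_u(\cdot,z)\varrho\big)$. Then $|f|\le1/2$, and $\varrho^\pm=(1\pm f)\varrho$ are probability densities. They satisfy
$$\frac{\mathsf S(\varrho^+)+\mathsf S(\varrho^-)}2\le\mathsf S(\varrho)-\frac12\int f^2\varrho,\qquad\frac{\mathsf I(\varrho^+)+\mathsf I(\varrho^-)}2=\mathsf I(\varrho)+\int\frac{|\nabla f|^2}{1-f^2}\,\varrho .$$
These quantities are finite for almost every $z$. Apply (2.7) to $\varrho^\pm$ and average:
$$\mathrm{Var}_\varrho F_u\le\tfrac83\tau\int|\nabla F_u|^2\varrho+32\big(\mathcal W(\varrho,\tau)+\delta\big).$$
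Now take the expectation over $z=X_T$ and use (3.3). ∎

## 4. Proof of Theorem B

### 4.1. Almost linear harmonic functions detect every tangent vector

Fix $x\in\mathcal C^\circ$ and $0\ne v\in T_x\mathcal C$, and put
$$b(t)=\sup\Big\{dP_tf(v)^2:\ f\in\mathcal T,\ \int|\nabla f|^2d\nu_t\le1\Big\}.$$
By the gradient bound, $b$ is nonincreasing and $b\le|v|^2$. Testing with a fixed $f$ such that $\nabla f(x)=v$ shows that $b(0+)=|v|^2$. The Poincaré inequality in (2.4) gives $b(t)\le\mathsf F_t(v,v)$.

**Lemma 4.1.** *There are absolute constants $K>8$ and $\eta_1,c_1\in(0,1)$ with the following property. If $T\ge K^2$, $T\delta\le c_1$ and $b(Kt)\ge(1-\eta_1)b(t)>0$, then $b(Tt/2)\ge b(t)/4$.*

The point is that the loss $1/4$ does not depend on $T$.

*Proof.* After dilating the cone and rescaling $v$, we may assume $t=1$ and $b(1)=1$. By the Riesz representation theorem there is a vector field $Y$ with $\|Y\|_{L^2(\nu_1)}=1$ and
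$$dP_1f(v)=\int\langle Y,\nabla f\rangle\,d\nu_1\qquad(f\in\mathcal T).$$
For $u\ge1$ put $Y_u=\mathbf E[Q_{1,u}Y(X_1)\mid X_u]$. By (2.3), $dP_uf(v)=\mathbf E\,df(Y_u)$. Hence
$$1-\eta_1\le b(u)\le\mathbf E|Y_u|^2\le1\qquad(1\le u\le K).$$

By (3.2), choose $s\in[3,4]$ with $\mathbf E\,\mathsf d_{T-s}(X_s)\le2c_1$. By (2.5), $\|Y_s\|_4\le1$. Define
$$\Xi=\frac1{\sqrt{T-s}}\int_s^T\langle Q_{s,u}Y_s,dB_u\rangle,\qquad W=\sqrt{2(T-s)}\,\big\langle Y_s,\nabla\log p_{T-s}(\cdot,X_T)(X_s)\big\rangle .$$
Formula (2.3) says that $W=\mathbf E[\Xi\mid X_s,X_T]$. We have $\|\Xi\|_2\le1$, and the Burkholder inequality gives $\|W\|_4\le\|\Xi\|_4\le C$. Moreover,
$$\|W\|_2^2=\mathbf E\,\mathsf F_{T-s}(Y_s,Y_s)\ge\mathbf E|Y_s|^2-\mathbf E\big[\min(1,\mathsf d_{T-s})|Y_s|^2\big]\ge1-\eta_1-\sqrt{2c_1}.\tag{4.1}$$
It follows that $\|\Xi-W\|_2^2\le\eta_1+\sqrt{2c_1}$.

The variable
$$\Xi'=\frac1{\sqrt{T-s}}\int_K^T\langle Q_{K,u}Y_K,dB_u\rangle$$
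depends only on the path on $[K,T]$. Since $Y_K=\mathbf E[Q_{s,K}Y_s\mid X_K]$, we have $\mathbf E|Q_{s,K}Y_s-Y_K|^2\le\eta_1$. The Itô isometry then gives
$$\|\Xi-\Xi'\|_2^2\le\eta_1+\frac K{T-s}\le\eta_1+\frac2K.$$
By the Markov property, the orthogonal projection of $W$ onto functions of the path on $[K,T]$ is $W'=\mathbf E[W\mid X_K,X_T]$. Therefore
$$\|W-W'\|_2\le\|W-\Xi'\|_2\le(\eta_1+\sqrt{2c_1})^{1/2}+(\eta_1+2/K)^{1/2}.\tag{4.2}$$

Truncating $W$ at height $\Lambda$ changes it by at most $C/\Lambda$ in $L^2$. Lemma 3.2 thus gives
$$\big\|W'-\mathbf E[W\mid X_T]\big\|_2\le\frac C\Lambda+\Lambda\Big(\frac2{\log(K/4)}+64c_1\Big)^{1/2}.\tag{4.3}$$
Choose $\Lambda$ large, then $K$ large, and then $\eta_1,c_1$ small. By (4.1)–(4.3), we obtain $\|\mathbf E[W\mid X_T]\|_2^2\ge1/2$.

On the other hand, for $f\in\mathcal T$ the definition of $b$ and (2.4) give
$$\mathbf E[Wf(X_T)]=\sqrt{2(T-s)}\,dP_Tf(v)\le\sqrt{2T\,b(T/2)}\,\|\nabla P_{T/2}f\|_{L^2(\nu_{T/2})}\le\sqrt{2b(T/2)}\,\|f\|_{L^2(\nu_T)}.$$
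Hence $2b(T/2)\ge1/2$. ∎

**Proposition 4.2.** *For each $\epsilon\in(0,1)$ there is $\delta(\epsilon)>0$, independent of $n$, with the following property. If $\delta\le\delta(\epsilon)$, then the differentials $dU_a$ with $\beta_a\le\epsilon$ span $T_x^*\mathcal C$ at every $x\in\mathcal C^\circ$.*

*Proof.* Choose an integer $m\ge1$ with $4^{-1/m}\ge1-\eta_1$ and $K^{m\epsilon/2}\ge4$. Put $T=2K^{2m}$ and $\delta(\epsilon)=c_1/T$. Fix $x$ and $v\ne0$.

Call $t$ *good* if $b(Kt)\ge(1-\eta_1)b(t)>0$. All small $t$ are good. If $t$ is good, Lemma 4.1 gives $b(K^{2m}t)\ge b(t)/4$. By pigeonholing, some $t'=K^it$ with $m\le i<2m$ is good, and it satisfies $(t')^{\epsilon/2}b(t')\ge t^{\epsilon/2}b(t)$. Iterating, we obtain
$$\limsup_{t\to\infty}t^{\epsilon/2}b(t)>0.\tag{4.4}$$

Suppose now that $dU_a(v)=0$ whenever $\beta_a\le\epsilon$. Write $x=(r,\omega)$ and $z=(\sqrt t\,y,\omega')$. Expanding the Bessel functions in Cheeger's formula for the heat kernel of a cone [Ch] gives
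$$p_t(x,z)=t^{-N/2}e^{-r^2/4t-y^2/4}\sum_{a,l\ge0}\frac{2^{1-N}\,u_a(\omega)u_a(\omega')}{l!\,\Gamma(\alpha_a+l+N/2)}\Big(\frac{ry}{4\sqrt t}\Big)^{\alpha_a+2l}.$$
Weyl's law and the polynomial bounds on $\|u_a\|_{C^1}$ allow termwise differentiation in $x$. By assumption, the terms of the sum with $\alpha_a+2l\le1+\epsilon$ have zero derivative along $v$. Differentiating $e^{-r^2/4t}$ produces a factor $t^{-1}$. So for $t\ge1$,
$$|d_xp_t(v)|\le C't^{-N/2-(1+\epsilon)/2}e^{-y^2/4+C'y}.$$
With the lower bound in (2.2), this gives $b(t)\le\mathsf F_t(v,v)\le C't^{-\epsilon}$, contradicting (4.4). ∎

### 4.2. The total excess

Put $S_k=\beta_1+\dots+\beta_k$, and normalize $U=(U_1,\dots,U_k)$ so that $EG=I$. Formula (2.9) with $\Pi=I$ gives $E|A|^2\le S_k$. If $S_k$ is small, Lemma 2.1 with $\sigma=S_k$ gives
$$E|H|^2\le CS_k,\qquad E\,\mathrm{tr}(G-5I)_+\le CS_k^2.\tag{4.5}$$

**Lemma 4.3.** *There is an absolute $\epsilon_0\in(0,1)$ such that $S_k\le2\epsilon_0$ implies $S_k\le C\delta$.*

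*Proof.* Start the process at $o$, and take $s=1/2$, $t=1$ and $T=33/2$. Then $X_s$ has law $\gamma$. By homogeneity, $G(X_u)$ has the same law as $(2u)^{\beta/2}G(X_s)(2u)^{\beta/2}$. Hence
$$e(u):=\mathbf E\,\mathrm{tr}\,G(X_u)=\sum_a(2u)^{\beta_a}.$$
For $u\in[s,T]$ and small $\epsilon_0$, this conjugation at most doubles the eigenvalues. So (4.5) gives $\mathbf E\,\mathrm{tr}(G(X_u)-10I)_+\le CS_k^2$.

Since $U$ is harmonic and $dU$ has polynomial growth, $Z_u=dU\circ Q_{s,u}$ is a martingale. Put
$$Z_u'=\mathbf E[Z_u\mid X_s,X_u]=dU\circ O_{s,u}.$$
Using $0\le I-O_{s,u}O_{s,u}^*\le I$ and Lemma 3.1, we get, for $u\in(s,T]$,
$$e(u)-\mathbf E|Z_u'|^2\le10\,\mathsf h(s,u)+\mathbf E\,\mathrm{tr}(G(X_u)-10I)_+\le\mu,\qquad\mu:=C(\delta+S_k^2).$$
Also $\mathbf E|Z_u'|^2\le\mathbf E|Z_u|^2\le e(u)$. It follows that
$$\|Z_T-Z_T'\|_2^2\le\mu,\qquad\|Z_t-Z_s\|_2^2\ge e(t)-e(s)-\mu .$$

Given $X_s$, the variable $Z_T'$ is a function of $X_T$ with mean $Z_s$. Applying (2.6) to its components gives
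$$\big\|\mathbf E[Z_T'\mid\mathcal F_t]-Z_s\big\|_2^2\le\frac{t-s}{T-s}\,\big(e(T)-e(s)\big)=\frac{e(T)-e(s)}{32}.$$
Since $Z_t=\mathbf E[Z_T\mid\mathcal F_t]$, we conclude that
$$e(t)-e(s)\le3\mu+\tfrac1{16}\big(e(T)-e(s)\big).$$
The left side is at least $S_k\log2$. For small $\epsilon_0$ we have $e(T)-e(s)\le4S_k$, because $\log33<4$. Thus $S_k\le C(\delta+S_k^2)$, and the last term can be absorbed. ∎

### 4.3. Conclusion

Let $k$ be the number of indices $a\ge1$ with $\beta_a\le\epsilon_0$. Take $\delta_0\le\delta(\epsilon_0)$ so small that the bound $C\delta$ in Lemma 4.3 is at most $\epsilon_0$. By induction on $i\le k$, we have $S_i\le S_{i-1}+\epsilon_0\le2\epsilon_0$, and hence $S_i\le C\delta$.

By (4.5), $E|H|^2<1$ if $\delta_0$ is small. This forces $k\le N$, since otherwise $G$ would be singular everywhere. Proposition 4.2 now shows that $k=N$ and that $dU$ is invertible on $\mathcal C^\circ$. The eigenvalue estimate follows from $S_N\le C\delta$ and (2.1).

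The map $U$ does not vanish on $\mathcal C^\circ$, since $dU(r\partial_r)=(\alpha_aU_a)_a$. It intertwines dilations of the cone with the action $\lambda\cdot y=(\lambda^{\alpha_a}y_a)_a$ on $\mathbb R^N\setminus\{0\}$. Each orbit of this action crosses the unit sphere exactly once, and transversally. So $U$ induces a local diffeomorphism $M\to S^n$ of the orbit spaces. This map is a covering, hence a diffeomorphism. Theorem B is proved. ∎

## 5. Rigidity under spectral pinching

**Proposition 5.1.** *There is an absolute $\sigma_0>0$ with the following property. Let $(M^n,g)$ be closed, let $0<\sigma\le\sigma_0$, and suppose that*
$$\mathrm{Ric}_g\ge(n-1-\sigma)g,\qquad R_g\ge n(n-1),\qquad\sum_{a=1}^N|\beta_a|\le\sigma,\qquad\theta\ge1 .$$
*Then $(M,g)$ is the unit sphere.*

The proof occupies this section. The cone has $\mathrm{Ric}\ge-\sigma r^{-2}\bar g$ and nonnegative scalar curvature. Bishop's theorem gives $0\le\log\theta\le C\sigma$.

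Take $k=N$, and now normalize $U$ by $EU_a^2=\alpha_a^{-2}$. Then
$$EG=\mathrm{diag}(1/\alpha_a),\qquad EH=-\mathrm{diag}(\beta_a/\alpha_a).$$
We will test (2.9) with a matrix $\Pi$ for which $G\Pi$ is scalar to first order. The curvature term is then controlled by the scalar curvature, up to a small quadratic error.

### Step 1. A priori bounds

Put $\mathcal E_0=E|A|^2+|\beta|^2$. Lemma 2.1 gives
$$E(|H|^2+|\nabla H|^2)\le C\mathcal E_0.$$
Since $\mathrm{tr}\,G\le N(2+|H|^2)$, the Hardy inequality gives $E(r^{-2}\mathrm{tr}\,G)\le C(1+\mathcal E_0)$. Formula (2.9) with $\Pi=I$ then gives $\mathcal E_0\le C\sigma(1+\mathcal E_0)$. Hence $\mathcal E_0\le C\sigma$.

Define
$$\xi=(\beta_aU_a)_a,\qquad q=\sum_a\beta_aU_a^2,\qquad\psi=\tfrac12(|U|^2-r^2),\qquad w=L\psi .$$
Direct computation gives
$$w=\mathrm{tr}\,H-2\psi-q,\qquad q+\tfrac12Lq=\mathrm{tr}(\beta G)-|\xi|^2.\tag{5.1}$$

The Poincaré inequality for $U_a^2$ gives $EU_a^4\le C+8\|U_a\|_4^2\|G_{aa}\|_2$, so $\|U_a\|_4\le C$. Therefore
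$$\|\xi\|_4\le C|\beta|,\qquad|\nabla q|^2\le4(1+|H|)|\xi|^2,\qquad\mathrm{Var}_\gamma\,q\le C|\beta|^2.\tag{5.2}$$

The tensor $\hat H=\sum_adU_a\otimes dU_a-\bar g$ has the same eigenvalues as $H$. It satisfies
$$\mathrm{div}_\gamma\hat H=-\sum_a\alpha_aU_a\,dU_a+\tfrac12d\,\mathrm{tr}\,G+r\,dr=\tfrac12dw.$$
Thus $Ew^2=-E\langle\nabla w,\nabla\psi\rangle=2E\langle\hat H,\nabla^2\psi\rangle$. Bochner's formula and the Hardy inequality for $|\nabla\psi|$ give
$$Ew^2=E\big(|\nabla^2\psi|^2+|\nabla\psi|^2+\mathrm{Ric}(\nabla\psi,\nabla\psi)\big)\ge\tfrac12E|\nabla^2\psi|^2.$$
Hence $Ew^2\le8E|H|^2$.

Now put
$$\phi=\tfrac12(w+q-Eq)=\tfrac12\mathrm{tr}\,H-\psi-\tfrac12Eq,$$
and let $\zeta$ be the truncation of $\phi$ to $[-\frac12,\frac12]$. We have shown that, for an absolute $C_1\ge1$,
$$E\phi=0,\qquad E\zeta^2\le E\phi^2\le C_1\mathcal E_0.\tag{5.3}$$
With $\mathcal E_1=E|\nabla\zeta|^2$, integration by parts gives
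$$\tfrac12E\langle\nabla\mathrm{tr}\,G,\nabla\zeta\rangle=\mathcal E_1-E(w\zeta).\tag{5.4}$$
Formula (2.9) with $\Pi=(1+\zeta)I$ now gives $\mathcal E_1\le E(w\zeta)+C\sigma\le C\sigma$.

Set
$$\mathcal E=\mathcal E_0+\mathcal E_1\le C\sigma,\qquad\rho=(|H|^2+\zeta^2)^{1/2}.$$
Then $E(\rho^2+|\nabla\rho|^2)\le C\mathcal E$.

Below, $o(\mathcal E)$ denotes a quantity bounded in absolute value by $\omega(\sigma)\mathcal E$, where $\omega(\sigma)\to0$ as $\sigma\to0$. The function $\omega$ may depend on fixed cutoff parameters, but not on $n$ or $M$.

### Step 2. The set where $\rho$ is not small

Fix $t>0$ and let $\Sigma=\{\rho\ge t\}$. Then $\gamma(\Sigma)\le C\sigma/t^2$. The entropy inequality and the log-Sobolev inequality in (2.8) give
$$E(\rho^21_\Sigma)\,\log\frac1{\gamma(\Sigma)}\le\mathrm{Ent}_\gamma(\rho^2)+(\log2)E\rho^2\le C\mathcal E .$$
So $E(\rho^21_\Sigma)=o(\mathcal E)$, and hence $\gamma(\Sigma)=o(\mathcal E)$. By Cauchy–Schwarz, (5.2) and (5.3), it follows that
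$$E\Big[\big(1+\rho^2+|\phi|+|\xi|^2+|\nabla q|^2\big)1_{\{\rho\ge t\}}\Big]=o(\mathcal E)\quad\text{for each fixed }t>0.\tag{5.5}$$
In particular, $E\zeta=E(\zeta-\phi)=o(\mathcal E)$. Splitting at an arbitrarily small $t$ also gives $E\min(\rho^3,1)=o(\mathcal E)$.

### Step 3. The volume

Let $\gamma_0$ be the standard Gaussian measure on $\mathbb R^N$. On $\{\rho<1/2\}$ we have $\zeta=\phi$, and $U$ is a local diffeomorphism. There $U^*\gamma_0=e^j\gamma$, where
$$j=\log\theta+\tfrac12\log\det G-\psi=m+\phi-\tfrac12(\mathrm{tr}\,H-\log\det G),\tag{5.6}$$
with $m=\log\theta+\tfrac12Eq=O(\sigma)$.

By Sard's theorem and the coarea formula, there is a regular value $t\in(\frac18,\frac14)$ such that $\Omega=\{\rho<t\}$ has $\gamma$-perimeter at most
$$8E\big(|\nabla\rho|1_{\{\rho\ge1/8\}}\big)=o(\mathcal E).$$
Let $\mathsf n(y)=\#(U^{-1}(y)\cap\Omega)$. The area formula gives
$$\int\mathsf n\,d\gamma_0=E(e^j1_\Omega)=1+O(\sqrt\sigma).$$

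Let $V$ be a smooth compactly supported vector field on $\mathbb R^N$ with $|V|\le1$. Its pullback to $\overline\Omega$ has length at most $2$, and $e^j\le C$ there. The divergence theorem on $\Omega$ gives
$$\int\mathsf n\,\mathrm{div}_{\gamma_0}V\,d\gamma_0=o(\mathcal E),$$
uniformly in $V$. So the Gaussian total variation of $\mathsf n$ is $o(\mathcal E)$.

The Cheeger inequality for $\gamma_0$ has a dimension-free constant, by Gaussian isoperimetry. It shows that $\mathsf n$ is within $o(\mathcal E)$ of a median in $L^1(\gamma_0)$. We may take this median to be an integer, and for small $\sigma$ it must be $1$. Thus
$$E(e^j1_\Omega)=1+o(\mathcal E).$$

On $\Omega$ we have $e^{j-m}=1+\phi+\frac12\zeta^2-\frac14|H|^2+O(\rho^3)$. Integrate this using $E\phi=0$ and Step 2, and take logarithms:
$$2\log\theta+Eq=\tfrac12E|H|^2-E\zeta^2+o(\mathcal E).\tag{5.7}$$

### Step 4. Integration by parts in the coordinates $U$

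Fix a small $\eta>0$. Choose a smooth logarithmic cutoff $\chi:[0,\infty)\to[0,1]$ that equals $1$ near $0$, vanishes on $[\eta,\infty)$, and satisfies $|t\chi'(t)|\le\eta$. Write $\chi$ also for $\chi(\rho)$, so that
$$\rho\,|\nabla\chi|\le\eta\,|\nabla\rho|.\tag{5.8}$$
We use $\simeq$, $\lesssim$ and $\gtrsim$ for equalities and inequalities that hold up to an error $C\eta\mathcal E+o(\mathcal E)$.

On the support of $\chi$, use $U$ as local coordinates, with coordinate fields $\partial_a$. There the metric has matrix $G^{-1}=I+O(\eta)$, and $e^j=1+O(\eta+\sigma)$. We have $A_a(\partial_b,\partial_c)=-\Gamma^a_{bc}$ and $\partial G^{-1}=-G^{-1}(\partial H)G^{-1}$. Hence
$$A_a(\partial_b,\partial_c)=\tfrac12(\partial_bH_{ac}+\partial_cH_{ab}-\partial_aH_{bc})$$
up to a tensor of norm $O(\eta|\nabla H|)$. Summing over repeated indices, we obtain
$$|A|^2=\tfrac34|\nabla H|^2-\tfrac12\,\partial_cH_{ab}\,\partial_bH_{ac}+O(\eta|\nabla H|^2).\tag{5.9}$$
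In particular, $|A|^2\le2|\nabla H|^2$ on the support of $\chi$ when $\eta$ is small.

The divergence of $V=V_b\partial_b$ with respect to $e^j\gamma=U^*\gamma_0$ is
$$\mathrm{div}_0V=\partial_bV_b-U_bV_b=\mathrm{div}_\gamma V+V(j).$$
Apply this to $V=\nabla U_a=G_{ab}\partial_b$. We get
$$D_a:=\partial_bH_{ab}-U_bH_{ab}=G_{ab}\,\partial_bj-\xi_a .$$
By (5.6), the vector $D=(D_a)$ satisfies
$$D=\partial\zeta-\xi+O\big(\eta(|\nabla\zeta|+|\nabla H|)\big).\tag{5.10}$$

We integrate by parts twice against $e^j\gamma$. In both cases (5.8) controls the derivatives of $\chi$, and (5.5) removes $\chi$ from the terms without derivatives.

First, since $\partial_b\xi_a=\beta_a\delta_{ab}$,
$$E(e^j\chi^2D\cdot\xi)=-E\big(e^jH_{ab}\,\partial_b(\chi^2\xi_a)\big)\simeq-E\,\mathrm{tr}(\beta H)\simeq|\beta|^2.$$
As $E(\chi^2|\xi|^2)\simeq|\beta|^2$, formula (5.10) gives
$$E(\chi^2\,\xi\cdot\partial\zeta)\simeq2|\beta|^2,\qquad E(\chi^2|D|^2)\lesssim\mathcal E_1-3|\beta|^2.\tag{5.11}$$

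Second, use the Gaussian identity
$$\mathrm{div}_0\big((\mathrm{div}_0V)V-V_c(\partial_cV_b)\partial_b\big)=(\mathrm{div}_0V)^2-V_bV_b-\partial_cV_b\,\partial_bV_c .$$
Integrate it for $V=\chi H_{ab}\partial_b$ and sum over $a$:
$$E(\chi^2\,\partial_cH_{ab}\,\partial_bH_{ac})\simeq E(\chi^2|D|^2)-E|H|^2 .$$
Together with (5.9) and (5.11), this gives
$$E(\chi^2|A|^2)\gtrsim\tfrac34E(\chi^2|\nabla H|^2)-\tfrac12\mathcal E_1+\tfrac32|\beta|^2+\tfrac12E|H|^2.\tag{5.12}$$

We also need $E(w\zeta)$. By (5.1) and (5.2), the function $q+\frac12Lq$ has standard deviation $O(\mathcal E)$. So (5.5) and (5.11) give
$$E\big((q-Eq)\zeta\big)\simeq\tfrac12E\langle\nabla q,\nabla\zeta\rangle\simeq E(\chi^2\,\xi\cdot\partial\zeta)\simeq2|\beta|^2 .$$
Also $E(\phi\zeta)\simeq E\zeta^2$ by (5.5). Since $w=2\phi-(q-Eq)$,
$$E(w\zeta)\simeq2E\zeta^2-2|\beta|^2.\tag{5.13}$$

### Step 5. The test matrix

Put $\kappa=\frac12+\frac1{32C_1}$, and apply (2.9) with
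$$\Pi=(1+\kappa\zeta)I-\chi^2H .$$
We estimate its four terms in order.

*The gradient term.* By (5.4), (5.8) and (5.13),
$$\tfrac12E\langle\nabla G,\nabla\Pi\rangle\simeq\kappa\big(\mathcal E_1-2E\zeta^2+2|\beta|^2\big)-\tfrac12E(\chi^2|\nabla H|^2).$$

*The Hessian term.* We have $1+\kappa\zeta\ge\frac12$ everywhere, and $\rho\le\eta$ on the support of $\chi$. Hence
$$E\langle\mathcal A,\Pi\rangle\gtrsim E(\chi^2|A|^2)+\tfrac12E\big((1-\chi^2)|A|^2\big).$$

*The curvature term.* Let $h_a\ge-1$ be the eigenvalues of $H$ at a point. For a suitable orthonormal basis $(e_a)$ of the tangent space,
$$\langle\mathcal R,\Pi\rangle=\sum_a\pi_a\,\mathrm{Ric}(e_a,e_a),\qquad\pi_a=(1+h_a)(1+\kappa\zeta-\chi^2h_a)\ge0 .$$
Because $\chi=1$ near $\rho=0$, there is a constant $C_\eta$, depending only on the cutoff, with
$$|\pi_a-(1+\kappa\zeta)|=\big|(1-\chi^2)h_a+\kappa\zeta h_a-\chi^2h_a^2\big|\le C_\eta\rho^2 .$$
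The scalar curvature hypothesis says that $\sum_a\mathrm{Ric}(e_a,e_a)\ge0$. Therefore
$$\langle\mathcal R,\Pi\rangle\ge\sum_a\big(\pi_a-\min_b\pi_b\big)\mathrm{Ric}(e_a,e_a)\ge-2C_\eta\,\sigma Nr^{-2}\rho^2 .$$
The Hardy inequality absorbs the factor $N$: we have $\sigma N\,E(r^{-2}\rho^2)\le C\sigma\mathcal E$. Hence $E\langle\mathcal R,\Pi\rangle\gtrsim0$.

*The right side.* By (5.1), $E\,\mathrm{tr}(\beta G)=Eq+E|\xi|^2\simeq Eq+|\beta|^2$. Next,
$$E\big(\zeta\,\mathrm{tr}(\beta G)\big)=(\mathrm{tr}\,\beta)E\zeta+E\big(\zeta\,\mathrm{tr}(\beta H)\big)\simeq0,\qquad E\big(\chi^2\mathrm{tr}(\beta GH)\big)\simeq-|\beta|^2 .$$
With (5.7), this gives
$$E\,\mathrm{tr}(\beta G\Pi)\simeq\tfrac12E|H|^2-E\zeta^2-2\log\theta+2|\beta|^2 .$$

Insert these four estimates into (2.9) and use (5.12). The terms $\frac12E|H|^2$ cancel, leaving
$$2\log\theta+(\kappa-\tfrac12)\mathcal E_1+(2\kappa-\tfrac12)|\beta|^2+\tfrac14E(\chi^2|\nabla H|^2)+\tfrac12E\big((1-\chi^2)|A|^2\big)\lesssim(2\kappa-1)E\zeta^2 .$$
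Since $|A|^2\le2|\nabla H|^2$ on the support of $\chi$, the last three terms on the left sum to at least $\mathcal E_0/8$. By (5.3), the right side is at most $\mathcal E_0/16$. Thus
$$2\log\theta+\frac{\mathcal E}{32C_1}\le C\eta\,\mathcal E+o(\mathcal E).$$

Choose $\eta$ small, and then $\sigma_0$ small. Since $\theta\ge1$, we obtain $\mathcal E=0$. In particular $\alpha_1=1$ and $\nabla^2U_1=0$, which means that $\nabla_g^2u_1=-u_1g$. By Obata's theorem, $(M,g)$ is the unit sphere. ∎

## 6. Proof of Theorem A

By Myers' theorem, $M$ is closed. Suppose that $|M|\ge|S^n|$. We show that $M$ is the unit sphere.

The metric $\tilde g=(1-\frac c{n-1})g$ satisfies $\mathrm{Ric}_{\tilde g}\ge(n-1)\tilde g$. Its volume is at least
$$\Big(1-\frac c{n-1}\Big)^{n/2}|S^n|\ge(1-c)|S^n|.$$
For small $c$, Theorem B gives $\sum_{a=1}^N|\tilde\lambda_a-n|\le Cnc$. Since $\lambda_a=(1-\frac c{n-1})\tilde\lambda_a$, we also have $\sum_{a=1}^N|\lambda_a-n|\le Cnc$. By (2.1), $\sum_{a=1}^N|\beta_a|\le Cc$. If $c$ is a sufficiently small absolute constant, Proposition 5.1 applies, and $M$ is the unit sphere.

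For the counterexample, take the product of the unit sphere $S^{n-2}$ with a round $2$-sphere of Gauss curvature $2n-3$. It satisfies
$$\mathrm{Ric}_g\ge(n-3)g,\qquad R_g=(n-2)(n-3)+2(2n-3)=n(n-1).$$
Since $|S^n|=\frac{2\pi}{n-1}|S^{n-2}|$, its volume is
$$\frac{4\pi}{2n-3}|S^{n-2}|=\frac{2n-2}{2n-3}|S^n|>|S^n| .$$
So the statement fails with $c=2$, and $\varepsilon_n^*\ge\frac{n-3}{n-1}$. ∎

## References

- [AGS] L. Ambrosio, N. Gigli, G. Savaré, *Metric measure spaces with Riemannian Ricci curvature bounded from below*, Duke Math. J. 163 (2014).
- [BGL] D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.
- [BKT] Z. Balogh, A. Kristály, F. Tripaldi, *Sharp log-Sobolev inequalities in CD(0,N) spaces with applications*, J. Funct. Anal. 286 (2024).
- [Bam] R. Bamler, *Entropy and heat kernel bounds on a Ricci flow background*, arXiv:2008.07093.
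- [Bray] H. Bray, *The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature*, thesis, Stanford University, 1997.
- [Bre] S. Brendle, *Rigidity phenomena involving scalar curvature*, Surveys in Differential Geometry 17 (2012).
- [Ch] J. Cheeger, *Spectral geometry of singular Riemannian spaces*, J. Differential Geom. 18 (1983).
- [CC] J. Cheeger, T. Colding, *On the structure of spaces with Ricci curvature bounded below. I*, J. Differential Geom. 46 (1997).
- [CK] B. Chow, R. Koirala, *The Fisher metric of the Ricci flow heat kernel*, arXiv:2608.14478.
- [FY] X.-Q. Fan, C. Yu, *A note on the equality case of Bray's conjecture*, arXiv:2608.22182.
- [Ge] J. Ge, *Heat kernel geometry and Gromov's volume growth conjecture*, arXiv:2608.13553.
- [Gi] N. Gigli, *On the differential structure of metric measure spaces and applications*, Mem. Amer. Math. Soc. 236 (2015).
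- [GM] N. Gigli, C. Mantegazza, *A flow tangent to the Ricci flow via heat kernels and mass transport*, Adv. Math. 250 (2014).
- [GV] M. Gursky, J. Viaclovsky, *Volume comparison and the $\sigma_k$-Yamabe problem*, Adv. Math. 187 (2004).
- [Hsu] E. Hsu, *Stochastic Analysis on Manifolds*, Amer. Math. Soc., 2002.
- [Ji] R. Jiang, *The Li–Yau inequality and heat kernels on metric measure spaces*, J. Math. Pures Appl. 104 (2015).
- [JLZ] R. Jiang, H. Li, H. Zhang, *Heat kernel bounds on metric measure spaces and some applications*, Potential Anal. 44 (2016).
- [JLW] X. Jiang, M. Li, Z. Wang, *On the proof of Bray's conjecture*, arXiv:2608.20215.
- [Ket] C. Ketterer, *Cones over metric measure spaces and the maximal diameter theorem*, J. Math. Pures Appl. 103 (2015).
- [KZ] B. Kong, X. Zhu, *Positive scalar curvature and volume growth*, arXiv:2608.14438.
- [Kw] K.-K. Kwong, *An improved volume bound under Ricci and scalar curvature lower bounds*, arXiv:2608.19196.
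- [MW] Y. Ma, B. Wang, *Ricci curvature integrals, local functionals, and the Ricci flow*, Trans. Amer. Math. Soc. Ser. B 10 (2023).
- [Per] G. Perelman, *Manifolds of positive Ricci curvature with almost maximal volume*, J. Amer. Math. Soc. 7 (1994).
- [Pet] P. Petersen, *On eigenvalue pinching in positive Ricci curvature*, Invent. Math. 138 (1999).
- [WZ] B. Wang, X. Zhao, *Canonical diffeomorphisms of manifolds near spheres*, arXiv:2109.14803.
- [Yu] W. Yuan, *Volume comparison with respect to scalar curvature*, Anal. PDE 16 (2023).
- [Zh] Y. Zhang, *Scalar curvature volume comparison theorems for almost rigid spheres*, preprint.
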